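\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\nr}{\operatorname{N}}

\title[Poincar\'e series of large index]{Hilbert--Siegel Poincar\'e series of large index and central values of twisted spinor $L$-functions}
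\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F30; Secondary 11F33, 11F41, 11F46, 11F67.}

\begin{document}

\begin{abstract}
We construct cusp forms of a prescribed large weight $k$ which are congruent to derivatives of a fixed non-cuspidal form, one for each odd prime up to a constant multiple of $\sqrt{k}$. From them we deduce (i) that the Poincar\'e series of weight $k$ and index $T$, in any degree and over any totally real field, is non-zero whenever the norm of $\det(2T)$ is at most $\exp(c\sqrt{k})$, and (ii) that for every class group character of an imaginary quadratic field of discriminant at most $\exp(\sqrt{k}/47)$ in absolute value, the twisted spinor $L$-function of some non-lift Siegel eigenform of degree two and weight $k$ is non-zero at the center.

\medskip
\noindent Keywords: Poincar\'e series, congruences, central $L$-values.
\end{abstract}

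\maketitle

\section{Introduction}

This paper concerns the old problem of deciding when a Poincar\'e series vanishes identically, in the setting of modular forms of several variables. Let $F$ be a totally real field of degree $d$, with ring of integers $\fo$ and different $\fd$. Fix an integer $n\geq 1$ and a non-zero ideal $\fa\subset\fo$, and put
$$
\Gamma=\left\{\left[\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\right]\in\Sp_{2n}(F)\ \middle|\ A,D\in M_n(\fo),\ B\in M_n(\fa^{-1}\fd^{-1}),\ C\in M_n(\fa\fd)\right\}.
$$
Up to conjugation these groups include the Hilbert modular groups, the Siegel modular groups and $\Sp_{2n}(\fo)$. Let $\Lambda$ be the set of symmetric $n\times n$ matrices $T$ over $F$ with $T_{ii}\in\fa$ and $2T_{ij}\in\fa$, and $\Lambda^+$ the subset of totally positive definite ones. A cusp form $f\in S_k(\Gamma)$ of even parallel weight $k$ has Fourier coefficients $a(f,T)$ indexed by $\Lambda^+$. We measure the size of $T\in\Lambda^+$ by the positive integer
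$$
\nr(T)=\nr_{F/\Q}(\det 2T).
$$
The Poincar\'e series $P_{k,T}$ represents the functional $f\mapsto a(f,T)$. Hence it is non-zero exactly when the spectral average
\begin{align}
\sum_{f}\frac{|a(f,T)|^2}{\langle f,f\rangle}, \label{average}
\end{align}
taken over an orthogonal basis of $S_k(\Gamma)$, is positive.

The usual approach is to expand \eqref{average} by a formula of Petersson type and to show that the diagonal term dominates. For $\SL_2(\Z)$, Rankin \cite{Rankin} obtained in this way the non-vanishing for indices up to $k^{2-\epsilon}$. Siegel Poincar\'e series were treated by Das and Sengupta \cite{DS} and by Das, Kohnen and Sengupta \cite{DKS}, and Hilbert Poincar\'e series by Kumari \cite{Kumari}; see also \cite{KST1} for a fixed index. In all the results in several variables that we know of, $\nr(T)$ is bounded by a power of $k$ when the group is fixed. Our first theorem goes beyond every such power.

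\begin{thm}\label{T1}
Set $w=4\lceil n/4\rceil$, and let $0<c<(w+1)^{-1}(8nd)^{-1/2}$. There is $k_0=k_0(F,n,c)$ such that
$$
P_{k,T}\neq 0\qquad\text{for all even $k\geq k_0$ and all $T\in\Lambda^+$ with $\nr(T)\leq\exp(c\sqrt{k})$.}
$$
The same holds, with the same $k_0$, for every subgroup of finite index in $\Gamma$ which contains all the translations of $\Gamma$.
\end{thm}

Thus $P_{k,T}$ can vanish only if $k\ll(1+\log\nr(T))^2$. The theorem does not settle the vanishing problem in full: it says nothing when $k$ is fixed and $T$ is arbitrarily large. Our interest is in the cases $n\geq 2$ or $F\neq\Q$, and we make no use of the additional structure available for elliptic modular forms.

For $F=\Q$ and $n=2$, averages like \eqref{average} encode central $L$-values. Let $E$ be an imaginary quadratic field of discriminant $-D$. We identify its class group $\Cl_E$ with the set of $\SL_2(\Z)$-classes of positive definite half-integral $T$ with $\det 2T=D$. For a character $\chi$ of $\Cl_E$ and a modular form $f$ on $\Sp_4(\Z)$, the Bessel period is
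$$
\mathcal B(f,\chi)=\sum_{T\in\Cl_E}\chi(T)^{-1}a(f,T).
$$
Suppose that $f$ is a cuspidal Hecke eigenform of even weight which is not a Saito--Kurokawa lift; we call such $f$ a \emph{non-lift eigenform}. Let $\pi_f$ be its automorphic representation and $\theta_\chi$ the automorphic induction of $\chi$ to $\GL(2)$. Furusawa and Morimoto \cite{FM} proved the generalized B\"ocherer conjecture, which expresses $|\mathcal B(f,\chi)|^2$ as a non-zero multiple of the central value of the degree eight $L$-function of $\pi_f\times\theta_\chi$. In particular,
\begin{align}
\mathcal B(f,\chi)\neq0\quad\Longrightarrow\quad L(1/2,\pi_f\times\theta_\chi)\neq0. \label{FMthm}
\end{align}
For fixed $E$ and growing $k$, averages of these values were studied by Kowalski, Saha and Tsimerman \cite{KST2} and by Blomer \cite{Blomer}, by means of Kitaoka's formula \cite{Kitaoka}. Our second theorem lets $D$ exceed every power of the size of the family, which is $O(k^3)$.

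\begin{thm}\label{T2}
Let $k$ be a sufficiently large even integer. For every imaginary quadratic field $E$ of discriminant $-D$ with $D\leq\exp(\sqrt{k}/47)$, and for every character $\chi$ of $\Cl_E$, there is a non-lift eigenform $f\in S_k(\Sp_4(\Z))$ such that
$$
\mathcal B(f,\chi)\neq0\qquad\text{and}\qquad L(1/2,\pi_f\times\theta_\chi)\neq0 .
$$
\end{thm}

Write $\eta_\Delta$ for the quadratic character of a fundamental discriminant $\Delta$. Taking for $\chi$ a genus character, we obtain the following.

\begin{cor}\label{C1}
Let $k$ be a sufficiently large even integer. Let $\Delta_1>0>\Delta_2$ be coprime fundamental discriminants, $\Delta_1=1$ being allowed, with $|\Delta_1\Delta_2|\leq\exp(\sqrt{k}/47)$. Then some non-lift eigenform $f\in S_k(\Sp_4(\Z))$ satisfies
$$
L(1/2,\pi_f\otimes\eta_{\Delta_1})\,L(1/2,\pi_f\otimes\eta_{\Delta_2})\neq0 .
$$
\end{cor}

Unlike the works quoted above, we estimate no Kloosterman sums. We start from a non-cuspidal form $G$ of small weight whose coefficient, or period, is visibly non-zero and of polynomial size. For every odd prime $p\ll\sqrt k$ we produce a cusp form of weight exactly $k$ whose $T$-th coefficient is congruent to $\nr(T)^{\nu}a(G,T)$ modulo $p$, for some $\nu\geq 1$. If $P_{k,T}$ vanished, all these primes would divide the single integer $\nr(T)a(G,T)$, which is too small for that. Proving non-vanishing by a congruence with an Eisenstein series is a classical idea (\cite{Mazur}, \cite{KZ}). The two tools that we use at each prime are also known. They are the theta operator and a form congruent to $1$, as in the theory of Serre and Swinnerton-Dyer \cite{SD}. For Siegel modular forms both are due to B\"ocherer and Nagaoka \cite{BN}, from whom we take the use of lattices with an automorphism of order $p$ and of covariant differential operators. We give constructions which are valid over any $F$.

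The plan of the paper is the following. In \S2 we fix notation for modular forms and congruences. In \S3 we construct the theta series that we need, and in \S4 a differential operator with cuspidal values. These are combined in \S5 to prove Theorem~\ref{T1}. In \S6 we take for $G$ a Klingen Eisenstein series, remove the Saito--Kurokawa lifts by a Hecke operator at $2$, and prove Theorem~\ref{T2}.

\medskip
\noindent
{\bf Basic notation and convention}: The set of real embeddings of $F$ is $\Sigma$, and $\Tr$ is the trace from $F$ to $\Q$. The trace of a matrix is $\tr$. All weights are even integers, and $p$ is always a prime number. We put $r=nd$.

\section{Preliminaries}

\subsection{Modular forms}
Let $\fH$ be the product of copies of the Siegel upper half space of degree $n$, indexed by $\Sigma$. For $g=(g_\sigma)\in\Sp_{2n}(\R)^\Sigma$ and $Z=(Z_\sigma)\in\fH$, set
$$
j(g,Z)=\prod_{\sigma\in\Sigma}\det(C_\sigma Z_\sigma+D_\sigma),\qquad (f|_kg)(Z)=j(g,Z)^{-k}f(gZ).
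$$
For a symmetric matrix $T$ over $F$ we write $q^T=\exp(2\pi i\sum_\sigma\tr(T^\sigma Z_\sigma))$. The space $M_k(\Gamma)$ consists of the holomorphic $\Gamma$-invariant functions $f$ of weight $k$ such that, for every $\gamma\in\Sp_{2n}(F)$, the Fourier expansion of $f|_k\gamma$ involves only totally positive semi-definite $T$. If only non-singular $T$ occur for every $\gamma$, then $f\in S_k(\Gamma)$. We write $f=\sum_{T\in\Lambda}a(f,T)q^T$.

\subsection{Poincar\'e series}\label{Poincare}
Let $\Gamma_\infty$ be the group of translations in $\Gamma$. For $T\in\Lambda^+$ and $k>2n$, the series
$$
P_{k,T}=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}q^T|_k\gamma
$$
converges absolutely to a cusp form. By unfolding, $\langle f,P_{k,T}\rangle$ equals $a(f,T)$ times a positive constant independent of $f\in S_k(\Gamma)$ (cf.\ \cite{Klingen}). Therefore
\begin{align}
P_{k,T}=0\quad\Longleftrightarrow\quad a(f,T)=0\ \text{ for all $f\in S_k(\Gamma)$}. \label{criterion}
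\end{align}
If $\Gamma_\infty\subset\Gamma'\subset\Gamma$ and $\Gamma'$ has finite index, then $P_{k,T}$ is the trace of the corresponding series for $\Gamma'$. So the last assertion of Theorem~\ref{T1} follows from the first.

\subsection{Congruences}
Let $\cR_p$ be the ring of complex numbers which are integral over the localization $\Z_{(p)}$. For two Fourier series indexed by $\Lambda$, the notation $f\equiv g\pmod p$ means that both have coefficients in $\cR_p$ and that $f-g$ has coefficients in $p\cR_p$.

For $\sigma\in\Sigma$, let $\partial^\sigma$ be the symmetric matrix of commuting derivations
$$
\partial^\sigma_{ij}=\frac{1+\delta_{ij}}{2\pi i}\,\frac{\partial}{\partial (Z_\sigma)_{ij}},
\qquad\text{and put}\qquad \Theta=\prod_{\sigma\in\Sigma}\det\partial^\sigma .
$$
The operator $\Theta$ is homogeneous of order $r$, and
\begin{align}
\partial^\sigma_{ij}\,q^T=(2T_{ij})^\sigma q^T,\qquad \Theta\, q^T=\nr_{F/\Q}(\det 2T)\,q^T. \label{symbol}
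\end{align}
For $T\in\Lambda$, the numbers $(2T_{ij})^\sigma$ are algebraic integers.

\section{Theta series}

\subsection{Split lattices}
Let $(V,Q)$ be a totally positive definite quadratic space over $F$ whose dimension is divisible by $8$. Put $b(x,y)=Q(x+y)-Q(x)-Q(y)$. We call an $\fo$-lattice $L$ in $V$ \emph{split} if for every finite place $v$ there is a decomposition $L_v=\cX_v\oplus\cY_v$ such that $Q$ vanishes on both summands and $b$ induces a perfect pairing $\cX_v\times\cY_v\to\fa\fo_v$. For $X=(x_1,\dots,x_n)\in V^n$, let $Q[X]$ be the matrix $(b(x_i,x_j)/2)$. If $L$ is split, then $Q[X]\in\Lambda$ for all $X\in L^n$, and
\begin{align}
\vartheta_L=\sum_{X\in L^n}q^{Q[X]}\ \in\ M_{(\dim V)/2}(\Gamma). \label{thetamodular}
\end{align}
This is the standard transformation law of theta series (see \cite{Shimura}). In terms of the Weil representation, the characteristic function of $L_v^n$ is fixed by the closure of $\Gamma$ in $\Sp_{2n}(F_v)$, because $L_v$ is hyperbolic and its dual for $\Tr\circ\, b$ is $(\fa\fd)^{-1}L_v$.

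The lattice $E_8\otimes\Z_\ell$ is a sum of four hyperbolic planes for every prime $\ell$. Starting from $E_8\otimes\fo$, and multiplying one of the two isotropic summands by $\fa$ at each place dividing $\fa$, we obtain a split lattice $L_0$ in the space $V_0=E_8\otimes F$ of dimension $8$.

\subsection{A theta series congruent to $1$}

\begin{lem}\label{Hasse}
For every odd prime $p$ there is $H\in M_{4(p-1)}(\Gamma)$, with coefficients in $\Z$, such that $H\equiv1\pmod p$.
\end{lem}
\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity. Equip $\Q(\zeta)$ with the positive definite bilinear form $\beta(x,y)=\Tr_{\Q(\zeta)/\Q}(x\bar y)$. Let $A=\Z[\zeta]$, and let $A^\vee$ be its dual lattice; the two agree at every prime other than $p$. Consider $W=\Q(\zeta)\otimes_\Q V_0$ with the bilinear form $\beta\otimes b$. It is totally positive definite of dimension $8(p-1)$. Write $L_{0,v}=\cX_v\oplus\cY_v$ as above and put
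$$
M_v=(A\otimes_\Z\cX_v)\oplus(A^\vee\otimes_\Z\cY_v).
$$
For $v\nmid p$ this is the completion of $A\otimes_\Z L_0$. Hence the $M_v$ are the completions of a lattice $M$ in $W$, which is split by construction. Multiplication by $\zeta$ is an isometry of $M$ of order $p$ without non-zero fixed vectors. So the non-zero $X\in M^n$ with a given $Q[X]$ fall into orbits of size $p$, and $H=\vartheta_M$ has the required properties.
\end{proof}

\subsection{Representation numbers}

\begin{lem}\label{seed}
Let $w=4\lceil n/4\rceil$. For every $T\in\Lambda^+$ there is $G\in M_w(\Gamma)$, with coefficients in $\Z$, such that
$$
1\leq a(G,T)\ll_{F,n}\nr(T)^{w}.
$$
\end{lem}
\begin{proof}
Let $L_1\subset V$ be the orthogonal sum of $w/4$ copies of $L_0\subset V_0$. Let $v$ be a finite place and $\alpha$ a generator of $\fa\fo_v$. Choose bases $x_1,\dots,x_w$ and $y_1,\dots,y_w$ of the isotropic summands of $L_{1,v}$ with $b(x_i,y_j)=\alpha\delta_{ij}$. Since $w\geq n$, we may form the vectors
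$$
e_i=x_i+\alpha^{-1}\Bigl(T_{ii}\,y_i+\sum_{j<i}2T_{ij}\,y_j\Bigr)\in L_{1,v}\qquad(1\leq i\leq n),
$$
and they satisfy $Q[(e_1,\dots,e_n)]=T$. At the real places $T$ is represented because it is totally positive definite. By the Hasse--Minkowski theorem there is $X_0\in V^n$ with $Q[X_0]=T$. At each of the finitely many $v$ with $X_0\notin L_{1,v}^n$, Witt's theorem gives an isometry of $V_v$ carrying $(e_1,\dots,e_n)$ to $X_0$, and we replace $L_{1,v}$ by its image. This produces a split lattice $L$ with $X_0\in L^n$. Put $G=\vartheta_L$. Then $a(G,T)\geq1$.

For the upper bound, let $L^*=(\fa\fd)^{-1}L$ be the dual of $L$ for $\Tr\circ\, b$. The covolume of $L$ is at least $1$, because $L\subset L^*$. By positivity and the Poisson summation formula,
\begin{align*}
e^{-2\pi r}a(G,T)&\leq\sum_{X\in L^n}e^{-2\pi\Tr\tr(T^{-1}Q[X])}\\
&\leq\nr_{F/\Q}(\det T)^{w}\sum_{X\in(L^*)^n}e^{-2\pi\Tr\tr(TQ[X])}.
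\end{align*}
The map $X\mapsto\Tr\tr(TQ[X])$ is a positive definite quadratic form on the $\Z$-lattice $(L^*)^n$ of rank $2wr$. Its values lie in $\Tr(\frac12\fd^{-2})=\delta\Z$, where $\delta>0$ depends only on $F$. By a packing argument, at most $(1+2\sqrt{t/\delta})^{2wr}$ vectors have value at most $t$. Hence the last sum is bounded in terms of $F$ and $n$.
\end{proof}

\section{A covariant differential operator}

The operator $\Theta$ does not preserve modularity, except in one weight. Namely, let $\phi$ be holomorphic on an open subset of $\fH$ and let $g\in\Sp_{2n}(\R)^\Sigma$. For any branch of $j(g,Z)^{1/2}$,
\begin{align}
\Theta\bigl(j(g,Z)^{-(n-1)/2}\phi(gZ)\bigr)=j(g,Z)^{-(n+3)/2}\,(\Theta\phi)(gZ). \label{Cayley}
\end{align}
This is the classical covariance of the Cayley operator, applied in each variable $Z_\sigma$. It is the case of weight $(n-1)/2$ of the transformation law of the Maass raising operator (\cite[\S19]{Maass}, \cite[Kapitel III]{Freitag}). We shall move a modular form to this weight by a fractional power of a second form.

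Let $\phi,\psi$ be holomorphic on $\fH$ and let $s\in\C$. Where $\psi\neq0$, and for any local branch of $\log\psi$, the Leibniz rule gives
\begin{align}
\psi^{r-s}\,\Theta(\psi^s\phi)=\psi^r\,\Theta\phi+R_s(\phi,\psi). \label{Leibniz}
\end{align}
Here $R_s(\phi,\psi)$ is a universal $\Z[s]$-linear combination of products
\begin{align}
(\mathsf D_0\phi)(\mathsf D_1\psi)\cdots(\mathsf D_r\psi), \label{monomials}
\end{align}
where the $\mathsf D_i$ are monomials in the $\partial^\sigma_{ij}$ and at least one of $\mathsf D_1,\dots,\mathsf D_r$ has positive order. The right-hand side of \eqref{Leibniz} is holomorphic on the whole of $\fH$. We denote it by $[\phi,\psi]_s$.

\begin{lem}\label{bracket}
Let $\phi\in M_\kappa(\Gamma)$ and $\psi\in M_h(\Gamma)$ with $h>0$, and put $s=\frac{n-1-2\kappa}{2h}$. Then $[\phi,\psi]_s\in S_{\kappa+rh+2}(\Gamma)$.
\end{lem}
\begin{proof}
We may assume $\psi\neq0$. We first show that
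\begin{align}
[\,\phi|_\kappa g,\ \psi|_hg\,]_s=[\phi,\psi]_s\,|_{\kappa+rh+2}\,g,\qquad g\in\Sp_{2n}(\R)^\Sigma. \label{covariance}
\end{align}
It suffices to check this near a point $Z$ with $\psi(gZ)\neq0$. Choose logarithms of $\psi$ near $gZ$ and of $j(g,\cdot)$ near $Z$; together they determine a logarithm of $\psi|_hg$. Since $hs+\kappa=(n-1)/2$, we have
$$
(\psi|_hg)^s\,(\phi|_\kappa g)(Z)=j(g,Z)^{-(n-1)/2}\,(\psi^s\phi)(gZ).
$$
Apply \eqref{Cayley} and multiply by $(\psi|_hg)^{r-s}$. The total exponent of $j(g,Z)^{-1}$ is $(n+3)/2+h(r-s)=\kappa+rh+2$, which proves \eqref{covariance}. In particular $[\phi,\psi]_s\in M_{\kappa+rh+2}(\Gamma)$.

To prove cuspidality, let $\gamma\in\Sp_{2n}(F)$ and put $\phi'=\phi|_\kappa\gamma$, $\psi'=\psi|_h\gamma$. A singular symmetric matrix over $F$ kills some non-zero $\xi\in F^n$. Fix $\xi$. For a Fourier series $u$ supported on totally positive semi-definite matrices, let $u_\xi$ be the subseries of the terms with $T\xi=0$. A sum of such matrices kills $\xi$ only if each summand does. Hence $u\mapsto u_\xi$ is multiplicative. It also commutes with derivatives, so
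$$
([\phi',\psi']_s)_\xi=[\phi'_\xi,\psi'_\xi]_s .
$$
By \eqref{covariance} it remains to show that the right-hand side is zero. This is clear from \eqref{Leibniz} and \eqref{monomials} if $\psi'_\xi=0$. Otherwise fix $\sigma\in\Sigma$. By \eqref{symbol}, the $n$ derivations $\sum_j\xi_j^\sigma\partial^\sigma_{ij}$ $(1\leq i\leq n)$ kill $\phi'_\xi$ and $\psi'_\xi$. They therefore kill every local branch of $(\psi'_\xi)^s\phi'_\xi$. By Cramer's rule, so does $\det\partial^\sigma$, and hence so does $\Theta$.
\end{proof}

\begin{lem}\label{thetaop}
Let $p$ be an odd prime and $h=4(p-1)$. If $\phi\in M_\kappa(\Gamma)$ has coefficients in $\cR_p$, then there is $\phi_1\in S_{\kappa+rh+2}(\Gamma)$ with $\phi_1\equiv\Theta\phi\pmod p$.
\end{lem}
\begin{proof}
Take $\phi_1=[\phi,H]_s$, with $H$ as in Lemma~\ref{Hasse} and $s$ as in Lemma~\ref{bracket}. We have $s\in\Z_{(p)}$, since $p\nmid 2h$. By \eqref{symbol}, every monomial of positive order in the $\partial^\sigma_{ij}$ sends $H$ to a series with coefficients in $p\cR_p$. Hence $R_s(\phi,H)\equiv0$, and $\phi_1\equiv H^r\Theta\phi\equiv\Theta\phi\pmod p$.
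\end{proof}

\section{Non-vanishing of Poincar\'e series}

The next proposition lets us work at many primes while the weight $k$ stays fixed.

\begin{prop}\label{main}
Let $G\in M_w(\Gamma)$ have coefficients in $\Z$. Let $k$ be an even integer and $p$ an odd prime with $8rp^2\leq k-w$. Then there are an integer $\nu\geq1$ and a cusp form $f_p\in S_k(\Gamma)$ such that
$$
k\equiv w+2\nu\pmod{p-1},\qquad f_p\equiv\Theta^\nu G\pmod p .
$$
\end{prop}
\begin{proof}
Put $h=4(p-1)$. As $k-w$ is even, there is $\nu$ with $1\leq\nu\leq h/2$ and $2\nu\equiv k-w\pmod h$. Applying Lemma~\ref{thetaop} $\nu$ times, we obtain a cusp form $g\equiv\Theta^\nu G\pmod p$ of weight $k'=w+\nu(rh+2)$. We have $k'\equiv k\pmod h$, and
$$
k'-w\leq\tfrac h2(rh+2)=8r(p-1)^2+4(p-1)\leq 8rp^2\leq k-w .
$$
So we may take $f_p=H^{(k-k')/h}g$, with $H$ as in Lemma~\ref{Hasse}.
\end{proof}

\noindent
{\bf The proof of Theorem~\ref{T1}.}
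Let $k$ be large and suppose that $P_{k,T}=0$. Let $G$ be the form attached to $T$ by Lemma~\ref{seed}, and put $x=\sqrt{(k-w)/(8r)}$. For each odd prime $p\leq x$, Proposition~\ref{main} and \eqref{criterion} give
$$
\nr(T)^\nu a(G,T)\equiv a(f_p,T)=0\pmod{p\cR_p}.
$$
The left-hand side is a rational integer, so $p$ divides the positive integer $\nr(T)\,a(G,T)$. This integer does not depend on $p$. Consequently
$$
\sum_{2<p\leq x}\log p\ \leq\ (w+1)\log\nr(T)+O_{F,n}(1).
$$
By the prime number theorem the left-hand side is $(1+o(1))\sqrt{k/(8nd)}$. Thus $\log\nr(T)>c\sqrt k$ as soon as $k\geq k_0(F,n,c)$. The assertion about subgroups was explained in \S\ref{Poincare}.
\qed

\section{Central values of twisted spinor $L$-functions}

In this section $F=\Q$, $\fa=\Z$ and $n=2$, so that $\Gamma=\Sp_4(\Z)$ and $r=2$. The theta series of Lemma~\ref{seed} is now a Maass lift, so it cannot be used to separate non-lift eigenforms from lifts. We replace it by a Klingen Eisenstein series.

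\subsection{Bessel periods of a Klingen Eisenstein series}
Let $\delta_{12}=\sum\tau(m)e^{2\pi imz}$ be the normalized cusp form of weight $12$ on $\SL_2(\Z)$. A non-zero multiple $G\in M_{12}(\Gamma)$ of its Klingen Eisenstein series has coefficients in $\Z$. It is a Hecke eigenform, with spinor zeta function $L(s,\delta_{12})L(s-10,\delta_{12})$ in the classical normalization (\cite{Kurokawa}). By Mizumoto's formula \cite{Mizumoto}, there is a constant $c_0\neq0$ such that
\begin{align}
a(G,T)=c_0\,D^{21/2}\,L(11,\eta_{-D})\sum_{m\geq1}\frac{\tau(m)\,b_T(m)}{m^{11}} \label{Miz}
\end{align}
for every $T\in\Lambda^+$ for which $-D=-\det 2T$ is a fundamental discriminant. Here $b_T(m)$ is the number of $y\in\Z^2$ with ${}^tyTy=m$, and $L(s,\eta_{-D})$ is the usual Dirichlet series.

\begin{lem}\label{Klingen}
For every imaginary quadratic field $E$ of discriminant $-D$ and every character $\chi$ of $\Cl_E$, the period $\mathcal B(G,\chi)$ is a non-zero algebraic integer. All its conjugates are $O(D^{21/2})$, with an absolute implied constant.
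\end{lem}
\begin{proof}
Let $w_E\leq6$ be the number of units of $E$. We have
$$
\sum_{T\in\Cl_E}\chi(T)^{-1}b_T(m)=w_E\,r_\chi(m),
$$
where $r_\chi(m)$ is the sum of $\chi$ over the integral ideals of norm $m$. Hence \eqref{Miz} gives
$$
\mathcal B(G,\chi)=c_0w_ED^{21/2}L(11,\eta_{-D})\Bigl(1+\sum_{m\geq2}\frac{\tau(m)r_\chi(m)}{m^{11}}\Bigr).
$$
An integer $m$ has at most $2\sqrt m$ divisors, so Deligne's bound yields $|\tau(m)r_\chi(m)|\leq4m^{13/2}$. The sum over $m\geq2$ is thus at most $4(\zeta(9/2)-1)<1/2$ in absolute value. Also $0<L(11,\eta_{-D})\leq\zeta(11)$. This shows that $0<|\mathcal B(G,\chi)|\ll D^{21/2}$. Since $G$ has coefficients in $\Z$, the period is an algebraic integer, and each of its conjugates has the form $\mathcal B(G,\chi')$ for a character $\chi'$ of $\Cl_E$.
\end{proof}

\subsection{Removal of the Saito--Kurokawa lifts}
Let $\mathbb T(m)$ be the Hecke operators on $M_k(\Gamma)$ in Andrianov's normalization \cite{Andrianov}. For an eigenform with eigenvalues $\lambda(m)$, the Euler factor at $2$ of the spinor zeta function is $\mathcal Q(2^{-s})^{-1}$, where
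$$
\mathcal Q(X)=1-\lambda(2)X+\bigl(\lambda(2)^2-\lambda(4)-2^{2k-4}\bigr)X^2-\lambda(2)2^{2k-3}X^3+2^{4k-6}X^4 .
$$
In weight $k$ we set $t_m=m^{-k}\mathbb T(m)$ and
$$
U=4-12\,t_2+16\,(t_2^2-t_4).
$$
Then $U$ acts on an eigenform by the scalar $\mathcal Q(2^{2-k})$. For a Saito--Kurokawa lift, $\mathcal Q(X)$ is divisible by $1-2^{k-2}X$ (\cite[\S6]{EZ}). As $S_k(\Gamma)$ has a basis of eigenforms, it follows that
\begin{align}
\text{$U S_k(\Gamma)$ is contained in the span of the non-lift eigenforms.} \label{nonlift}
\end{align}
On the other hand, from $\tau(2)=-24$ we find $UG=uG$ with
\begin{align}
u=(1+24\cdot2^{-10}+2^{-9})(1+24+2^{11})=2^{-9}\cdot3^2\cdot5^2\cdot7\cdot691 . \label{u}
\end{align}

\begin{lem}\label{Hecke}
Let $p$ be an odd prime and $\nu\geq1$, and suppose that $k\equiv12+2\nu\pmod{p-1}$. If $f\in M_k(\Gamma)$ satisfies $f\equiv\Theta^\nu G\pmod p$, then $Uf\equiv u\,\Theta^\nu G\pmod p$.
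\end{lem}
\begin{proof}
Let $m\in\{2,4\}$. Choose block upper triangular representatives for the cosets defining $\mathbb T(m)$, and group them according to their lower right block $Y$. This gives
$$
a(t_mf,T)=m^{-3}\sum_{Y}\Bigl(\frac{m}{\det Y}\Bigr)^{k}g(Y,T)\,a(f,T_Y),\qquad T_Y=m^{-1}\,Y\,T\,{}^tY .
$$
Here $Y$ runs over a finite set of integral matrices for which $|\det Y|$ is a power of $2$, and $a(f,T_Y)=0$ if $T_Y\notin\Lambda$. The number $g(Y,T)$ is a sum of roots of unity which does not depend on $k$ or $f$.

Suppose that $f\equiv\Theta^\nu G'\pmod p$ for some $G'\in M_{12}(\Gamma)$ with coefficients in $\cR_p$. Since $\det2T_Y=(\det Y/m)^2\det2T$, we obtain
$$
a(t_mf,T)\equiv(\det2T)^\nu\,m^{-3}\sum_Y\Bigl(\frac m{\det Y}\Bigr)^{k-2\nu}g(Y,T)\,a(G',T_Y)\pmod{p\cR_p}.
$$
By Fermat's little theorem the exponent $k-2\nu$ may be replaced by $12$. Thus $t_mf\equiv\Theta^\nu t_mG'\pmod p$. We apply this to the pairs $(f,G)$ and $(t_2f,t_2G)$, and conclude that $Uf\equiv\Theta^\nu UG\pmod p$.
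\end{proof}

\subsection{The proof of Theorem~\ref{T2}}
Suppose that $\mathcal B(f,\chi)=0$ for all non-lift eigenforms $f\in S_k(\Gamma)$. Put $x=\sqrt{k-12}/4$. Let $S$ be the set of primes $p\leq x$ which do not divide $2\cdot3\cdot5\cdot7\cdot691\cdot D$. For $p\in S$, let $f_p$ and $\nu$ be given by Proposition~\ref{main}, applied to the Klingen series $G$. By \eqref{nonlift} and Lemma~\ref{Hecke},
$$
0=\mathcal B(Uf_p,\chi)\equiv u\,D^\nu\,\mathcal B(G,\chi)\pmod{p\cR_p}.
$$
By \eqref{u}, the number $uD^\nu$ is a unit of $\Z_{(p)}$. Hence $\mathcal B(G,\chi)\in p\cR_p$ for every $p\in S$, and so $\mathcal B(G,\chi)/\prod_{p\in S}p$ is an algebraic integer. It is non-zero by Lemma~\ref{Klingen}, so one of its conjugates has absolute value at least $1$. The same lemma now gives $\prod_{p\in S}p\ll D^{21/2}$. The primes $p\leq x$ outside $S$ have product $O(D)$. Therefore
$$
(1+o(1))\frac{\sqrt k}{4}=\sum_{p\leq x}\log p\leq\frac{23}{2}\log D+O(1),
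$$
that is, $\log D\geq(1+o(1))\sqrt k/46$. For large $k$ this contradicts $D\leq\exp(\sqrt k/47)$. Thus some non-lift eigenform has $\mathcal B(f,\chi)\neq0$, and \eqref{FMthm} completes the proof.
\qed

\medskip
To deduce Corollary~\ref{C1}, take $E=\Q(\sqrt{\Delta_1\Delta_2})$ and let $\chi$ be the genus character attached to the factorization $-D=\Delta_1\Delta_2$. Then
$$
L(s,\pi_f\times\theta_\chi)=L(s,\pi_f\otimes\eta_{\Delta_1})\,L(s,\pi_f\otimes\eta_{\Delta_2}).
$$

\end{document}
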